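\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\HD}{\mathrm{HD}}
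\newcommand{\BD}{\overline{\mathrm{BD}}}
\newcommand{\Gen}{\mathrm{Gen}}
\newcommand{\dfib}{d_{\mathrm{fib}}}
\newcommand{\dtr}{d_{\mathrm{tr}}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Transversality of nonlinear expanding endomorphisms]{Transversality of nonlinear expanding endomorphisms of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Furstenberg's intersection inequality for nonlinear maps. If $f$ and $g$ are real-analytic expanding endomorphisms of the circle, then exactly one of the following holds. Either some iterates of $f$ and $g$ become analytically conjugate on finite covers, or
$$\BD(h(A)\cap B)\le\max\{0,\HD(A)+\HD(B)-1\}$$
for every closed $f$-invariant set $A$, every closed $g$-invariant set $B$ and every $C^1$ diffeomorphism $h$ between arcs. For linear maps this is the theorem of Shmerkin and Wu. In the second case we obtain the same bound for the sets of generic points of ergodic measures. We also obtain a nonlinear Host theorem: almost every point of an ergodic $f$-invariant measure of positive entropy is generic for the absolutely continuous invariant measure of $g$. The proofs rest on a bound for the dimension of conditional measures on the fibers of a synchronized natural extension, valid for all its ergodic measures.
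\end{abstract}

\maketitle

\noindent\textbf{Keywords:} Expanding endomorphisms, intersections of invariant sets, conditional measures, natural extensions, entropy, dimensions, generic points, continued fractions.

\tableofcontents

\section{Introduction}

We study how the invariant sets and the invariant measures of two expanding maps can meet. Our aim is to show that, for real-analytic expanding endomorphisms of the circle $\T=\R/\Z$, they are always in general position, unless the two maps agree up to iteration, finite covers and a change of coordinates.

For linear maps this principle is due to Furstenberg \cite{Fu}. He conjectured that if $\log p/\log q$ is irrational, and $A,B$ are closed sets invariant under $x\mapsto px$ and $x\mapsto qx$ respectively, then the dimension of $h(A)\cap B$ is no larger than a count of codimensions predicts, for \emph{every} invertible affine map $h$. This was proved by Shmerkin \cite{Sh} and by Wu \cite{Wu}, in the form
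\begin{equation}\label{main}
\BD\big(h(A)\cap B\big)\le\max\{0,\ \HD(A)+\HD(B)-1\},
\end{equation}
where $\HD$ is the Hausdorff dimension and $\BD$ the upper box dimension. Another proof was given by Austin \cite{Au}. All these proofs use the fact that, under magnification, the slope of a line moves by an irrational rotation. For nonlinear maps the slope is driven by the orbit itself, and nothing forces it to equidistribute.

Our starting point is the work of Mihailescu and Urba\'nski \cite{MU} on conformal skew products and natural extensions. They find the dimension of conditional measures on fibers, for equilibrium states and under an open set condition, and use it to describe the expansions of numbers which are not typical for Lebesgue measure. The inequality \eqref{main} is also a statement about fibers, namely about the slices of $A\times B$ by curves. However, the measures produced by an exceptional slice are arbitrary invariant measures, and in the direction transverse to the slices there are heavy overlaps.

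In Section \ref{s-entropy} we therefore consider binary expansions whose digits form an arbitrary stationary sequence of real numbers. Theorem \ref{t-hidden} says that if such an expansion has dimension less than $1$, then overlaps at one scale persist at much finer scales. Its proof uses the inverse theorem of Hochman \cite{Ho} and follows the scheme he introduced for self-similar measures. Related extensions of his results can be found in \cite{BHR}, \cite{RS} and \cite{JR}.

In Section \ref{s-systems} we recall Sullivan's limit geometries of a conformal system \cite{Su}. We call the transition maps between them \emph{holonomies}, and use them to define \emph{independent} pairs of systems. In Section \ref{s-extension} we run the natural extensions of two systems at a common scale, in the spirit of the renormalization of Moreira and Yoccoz \cite{MY}. The central result is Theorem \ref{t-fiber} in Section \ref{s-fibers}. For independent systems and for every ergodic measure, if the conditional measures on fibers have positive dimension, then the transverse dimension is $1$. The idea is that otherwise one could describe cheaply several points lying very accurately on one fiber. The shape of that fiber would then reveal a long piece of the past, while the past and the future are almost independent. In Section \ref{s-intersections} we deduce \eqref{main} for independent $C^\infty$ systems, in Theorem \ref{t-sets}. The passage from slices to stationary measures is Furstenberg's, and its combination with a projection theorem is also the strategy of \cite{Au}.

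In Section \ref{s-circle} we turn to real-analytic expanding endomorphisms $f,g$ of $\T$. We call them \emph{commensurable} if a lift of an iterate of $f$ is conjugate to a lift of an iterate of $g$ by a real-analytic diffeomorphism $\phi$ of $\R$ such that
\begin{equation}\label{comm}
\phi(x+m)=\phi(x)+n\qquad\text{for some non-zero integers } m,n.
\end{equation}
Using a theorem of Gao and Shen \cite{GS}, we show in Theorem \ref{t-rigid} that a single common holonomy forces commensurability. This gives our main result, Theorem \ref{t-main}: \emph{the inequality \eqref{main} holds for all closed invariant sets and all $C^1$ diffeomorphisms $h$ between arcs if and only if $f$ and $g$ are not commensurable.} In particular it holds whenever the degrees are multiplicatively independent, for instance for
$$
f(x)=2x+\alpha\sin2\pi x,\qquad g(x)=3x+\beta\sin 2\pi x,\qquad |\alpha|,|\beta|<\tfrac1{2\pi}.
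$$
It also holds for most pairs of the same degree, which has no counterpart in the linear theory.

In Section \ref{s-generic} we apply these results to the orbits of individual points. Theorem \ref{t-generic} bounds the dimension of the set of points with prescribed statistics under both maps. In Theorem \ref{t-host} we prove that, \emph{if $f$ and $g$ are not commensurable and $\mu$ is an ergodic $f$-invariant measure of positive entropy, then}
$$
\frac1n\sum_{i=0}^{n-1}\delta_{g^i(x)}\longrightarrow m_g\qquad\text{for $\mu$-a.e. } x,
$$
where $m_g$ is the absolutely continuous invariant probability of $g$. For linear maps this is the theorem of Host \cite{Hos}, as completed by Hochman and Shmerkin \cite{HS}. The latter authors treat also many measures defined by a nonlinear $f$, but they point out that their method depends on the piecewise linearity of $g$. Simmons and Weiss \cite{SW} reach the Gauss map, for self-similar measures, through homogeneous dynamics. We end with an application to continued fractions with bounded digits.

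Two limitations should be stated. We work with finite alphabets. Also, for a commensurable pair we show that \eqref{main} fails for some $h$, but we do not determine for which $h$ it fails.

Sums and convolutions of nonlinear Cantor sets, and normality of their points in integer bases, have been studied by many authors; see for example \cite{MY}, \cite{HS1}, \cite{HS}, \cite{ARW1}, \cite{ARW2}. Such results give no upper bound for an individual slice.

\section{Entropy of Stationary Expansions}\label{s-entropy}

Logarithms are to base $2$. For $z\in\R$ put $[z]_n=\lfloor2^nz\rfloor$, and for a probability measure $\beta$ on $\R$ let $H_n(\beta)$ be the Shannon entropy of $[\,\cdot\,]_n$ under $\beta$. A random variable is identified with the $\sigma$-algebra it generates. We use without comment that a conditional entropy of $[Z]_n$ changes by $O(1)$ if $Z$ is moved by $O(2^{-n})$, or is replaced by its image under a uniformly bi-Lipschitz map, which may depend on the conditioning. By concavity, $H_n(\vartheta*\beta)\ge H_n(\beta)-O(1)$.

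If $J$ is a dyadic interval of level $i$ and $\beta_J$ is the normalized restriction of $\beta$ to $J$, we call $\ell^{-1}H_{i+\ell}(\beta_J)\in[0,1]$ the \emph{$\ell$-entropy} of $J$ for $\beta$. The following is \cite[Theorem 2.7]{Ho}, with $[0,1]$ rescaled to $[-2,2]$.

\begin{thm}[Hochman]\label{t-inverse}
For every $\e>0$ and $\ell\ge1$ there is $\kappa>0$ such that the following holds for all large $m$. If $\beta,\vartheta$ are probability measures on $[-2,2]$ and $H_m(\vartheta*\beta)<H_m(\beta)+\kappa m$, then all but at most $\e m$ of the levels $1\le i\le m$ are of one of two types:
\begin{itemize}
\item[(U)] the intervals of level $i$ with $\ell$-entropy for $\beta$ above $1-\e$ have total $\beta$-mass above $1-\e$;
\item[(A)] the intervals of level $i$ with $\ell$-entropy for $\vartheta$ below $\e$ have total $\vartheta$-mass above $1-\e$.
\end{itemize}
\end{thm}

In this section $\sigma$ is an invertible ergodic transformation of a standard probability space $(\Omega,\PP)$, and $\cF_n=\sigma^{-n}\cF_0$ is an increasing sequence of $\sigma$-algebras.

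\begin{dfn}
A measurable function $t:\Omega\to[-1,1]$ is a \emph{stationary expansion} with respect to $(\cF_n)$ if, writing $t_n=t\circ\sigma^n$, the digit $e_n=2t_{n-1}-t_n$ is $\cF_n$-measurable.
\end{dfn}

For such a function and $n\ge0$ we have
\begin{equation}\label{expansion}
t=T_n+2^{-n}t_n,\qquad\text{where }\ T_n=\sum_{j=1}^n2^{-j}e_j\ \text{ is $\cF_n$-measurable.}
\end{equation}
Let $\beta_\omega$ be the conditional law of $t$ given $\cF_0$, and put $G_m(\omega)=H_m(\beta_\omega)$. The conditional law of $t_n$ given $\cF_n$ is then $\beta_{\sigma^n\omega}$.

\begin{lem}\label{l-dim}
The functions $G_m/m$ converge in $L^1$ to a constant $\gamma\in[0,1]$.
\end{lem}

\begin{proof}
Under $\PP(\,\cdot\,|\cF_0)$, the difference $G_{i+\ell}-G_i$ is the entropy of $[t]_{i+\ell}$ given $[t]_i$. Condition further on $\cF_i$. By \eqref{expansion}, $[t]_i$ then takes at most three values, so
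$$
G_{i+\ell}-G_i\ge\EE(G_\ell\circ\sigma^i\,|\,\cF_0)-O(1).
$$
The sum of the left sides over $0\le i<m$ is at most $\ell(G_m+\ell)$. Hence
$$
\frac{G_m}m\ge\frac1\ell\,\EE\Big(\frac1m\sum_{i<m}G_\ell\circ\sigma^i\,\Big|\,\cF_0\Big)-O\Big(\frac1\ell\Big)-\frac\ell m .
$$
By the ergodic theorem the first term on the right tends to $\EE G_\ell/\ell$ in $L^1$. With $\gamma=\limsup\EE G_\ell/\ell$ we get $\EE(\gamma-G_m/m)^+\to0$. Since $\limsup\EE G_m/m=\gamma$, the lemma follows.
\end{proof}

We write $\dim(t\,|\,\cF_0)$ for this constant $\gamma$.

\begin{lem}\label{l-growth}
Suppose that $\gamma<1$ and let $0<\e<1$. There is $\kappa>0$ such that, for every large $m$, there is a set $\Omega_m\in\cF_0$ with $\PP(\Omega_m)\ge1-\e$ and the following property. If $\omega\in\Omega_m$ and $\vartheta$ is a probability measure on an interval $[k,k+1)$, $k\in\Z$, with $H_m(\vartheta)\ge\e m$, then
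$$
H_m(\vartheta*\beta_\omega)\ge H_m(\beta_\omega)+\kappa m.
$$
\end{lem}

\begin{proof}
Let $z$ be uniformly distributed in $[0,1]$ and independent of $\omega$. Fix $\ell$ and put $q=\lfloor\sqrt\ell\rfloor$ and $\cG_i=\cF_0\vee z\vee[t+z]_i$. Let $h_i$ be $1/\ell$ times the entropy of the conditional law of $[t+z]_{i+\ell}$ given $\cG_i$. Thus $h_i$ is the $\ell$-entropy of a random interval of level $i$ for the translate of $\beta_\omega$ by $z$. Define $h_i^*$ in the same way with $\cG_i\vee\cF_{i+q}$ in place of $\cG_i$.

With probability at least $1-2^{1-q}$, the distance from $T_{i+q}+z$ to $2^{-i}\Z$ exceeds $2^{-i-q}$. On this event $[t+z]_i$ is determined by $\cF_{i+q}$ and $z$, so $\ell h_i^*=G_{\ell-q}\circ\sigma^{i+q}+O(1)$. By Lemma \ref{l-dim}, $\EE|h_i^*-\gamma|\le\e_\ell$ for all $i$, where $\e_\ell\to0$ as $\ell\to\infty$. Concavity gives $h_i\ge\EE(h_i^*|\cG_i)$, and so $\EE(\gamma-h_i)^+\le\e_\ell$. On the other hand $\frac1m\sum_{i=1}^m\EE h_i\to\gamma$, by telescoping. Therefore
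$$
\limsup_{m\to\infty}\frac1m\sum_{i=1}^m\EE|h_i-\gamma|\le2\e_\ell .
$$
Take $\e_1<\min\{\e/10,(1-\gamma)/2\}$, and fix $\ell$ so large that $\frac1m\sum_i\PP(h_i>1-\e_1)<\e\e_1$ for all large $m$. Let $\Omega_m$ be the set where $\frac1m\sum_i\PP(h_i>1-\e_1\,|\,\cF_0)<\e_1$. By Markov's inequality, $\PP(\Omega_m)\ge1-\e$.

If $\omega\in\Omega_m$, then some translate $\beta$ of $\beta_\omega$ has at most $2\e_1m$ levels of type (U) with parameters $\e_1,\ell$. Let $2\kappa$ be the constant which Theorem \ref{t-inverse} gives for these parameters. We may assume $k=0$. If $H_m(\vartheta*\beta)<H_m(\beta)+2\kappa m$, then all but $3\e_1m$ levels are of type (A). At those levels $H_{i+\ell}(\vartheta)-H_i(\vartheta)\le2\e_1\ell$. Summing over $i$ gives $H_m(\vartheta)\le5\e_1m+\ell<\e m$, contrary to the assumption. Translating $\beta$ back changes the entropies by $O(1)$.
\end{proof}

For a finite partition $\cQ$ we write $\cQ_j=\sigma^{-j}\cQ$ and $\cQ_n^N=\bigvee_{n<j\le N}\cQ_j$.

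\begin{thm}[Persistence of overlaps]\label{t-hidden}
Suppose that $\dim(t\,|\,\cF_0)<1$ and let $\e>0$. There is a finite $\cF_0$-measurable partition $\cQ$ such that, for all large $N$ and all $0\le n\le N$,
$$
H\big([t]_N\,\big|\,\cF_0\vee[t]_n\vee\cQ_n^N\big)\le\e N .
$$
\end{thm}

\begin{proof}
It is enough to obtain the bound $5\e N$. Take $\kappa$ from Lemma \ref{l-growth} and a large $m$. Below, $O(1)$ does not depend on $m$. Choose a finite $\cF_0$-measurable partition $\cQ$ such that $\Omega_m$ is a union of atoms, and such that on each atom the digit $e_0$ varies by at most $2^{-m}$ and the law of $[\,\cdot\,]_m$ under $\beta_\omega$ varies by at most $1/m$ in total variation. For each atom $Q$ let $\beta_Q$ be one of the measures $\beta_\omega$, $\omega\in Q$. Then $H_m(\beta_Q)=G_m+O(1)$ on $Q$.

For $j\ge0$ put $\cH_j=\cF_0\vee\cQ_j\vee[T_j]_j$, which is contained in $\cF_j$. Let $\vartheta_j$ be the conditional law of $2^jT_j$ given $\cH_j$, and let $Q$ be the atom containing $\sigma^j\omega$. We have $2^jt=2^jT_j+t_j$. Given $\cH_j$, the joint law of $2^jT_j$ and $[t_j]_m$ is within $1/m$, in total variation, of the product of $\vartheta_j$ and the law of $[\,\cdot\,]_m$ under $\beta_Q$. Only $O(2^m)$ dyadic intervals are involved, so
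$$
H([t]_{j+m}\,|\,\cH_j)\ge\EE H_m(\vartheta_j*\beta_Q)-O(1)\ge\EE G_m+\kappa m\,p_j-O(1),
$$
where $p_j=\PP\big(\sigma^j\omega\in\Omega_m,\ H_m(\vartheta_j)\ge\e m\big)$. Since $[T_j]_j$ and $[t]_j$ differ by at most $1$, we also have
$$
H([t]_{j+m}\,|\,\cH_j)\le\EE G_{j+m}-\EE G_j+O(1).
$$
The average of $\EE G_{j+m}-\EE G_j$ over $0\le j<N$ tends to $\gamma m$. Hence
$$
\limsup_{N\to\infty}\frac1N\sum_{j<N}p_j\le\frac{\gamma m-\EE G_m+O(1)}{\kappa m}<\e,
$$
provided $m$ is large enough.

Now let $\Phi(j)=H([t]_j\,|\,\cF_0\vee\cQ_n^N)$ and $n<j\le N-m$. The partition $\cQ_n^N$ refines $\cQ_j$ and determines $t_j$ up to $O(2^{-m})$. Therefore
$$
\Phi(j+m)-\Phi(j)\le\EE H_m(\vartheta_j)+O(1)\le(2\e+p_j)m+O(1).
$$
The increments of $\Phi$ lie in $[0,1]$. Summing over $j$ and dividing by $m$, we obtain $\Phi(N)-\Phi(n)\le(3\e+O(1/m))N+2m\le5\e N$ for large $N$. This is the required bound.
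\end{proof}

\section{Conformal Systems and Their Holonomies}\label{s-systems}

Let $I=[0,1]$. By a \emph{conformal system} we mean a finite family $\cS=\{\varphi_i\}_{i\in E}$ of at least two $C^\infty$ maps $\varphi_i:I\to I$, with $0<\varphi_i'<1$, such that the intervals $\varphi_i((0,1))$ are pairwise disjoint. For a word $w=w_1\ldots w_n$ of length $|w|=n\ge0$, put $\varphi_w=\varphi_{w_1}\circ\cdots\circ\varphi_{w_n}$ and $I_w=\varphi_w(I)$. Let $\pi:E^\N\to I$ be the coding map.

We recall some standard facts, for which see \cite{PU}. By bounded distortion, $\varphi_w'\asymp|I_w|$ and $|\varphi_w^{(j)}|\le C_j|I_w|$ for all $j\ge1$. The image under $\pi$ of an ergodic shift-invariant measure is exact dimensional, and its dimension is the entropy divided by the Lyapunov exponent. Disjointness gives the following.

\begin{obs}\label{o-count}
For every $C\ge1$, the number of words $w$ such that $\rho/C\le|I_w|\le C\rho$ and $I_w$ meets a given interval of length $\rho$ is bounded independently of $\rho$.
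\end{obs}

A \emph{past} is a left-infinite word $\theta=\ldots i_{-1}i_0$. Its \emph{limit geometry} (\cite{Su}, \cite{MY}) is the diffeomorphism of $I$ given by
$$
k_\theta=\lim_{n\to\infty}\frac{\varphi_{w_n}-\varphi_{w_n}(0)}{|I_{w_n}|},\qquad w_n=i_{-n}\ldots i_0 .
$$
The bounds above show that the limit exists in $C^\infty$, uniformly in $\theta$. So $\theta\mapsto k_\theta$ is continuous in the $C^\infty$ topology, and the maps $k_\theta$ are uniformly bi-Lipschitz. From the definition,
\begin{equation}\label{cocycle}
k_\theta\circ\varphi_w=k_\theta(\varphi_w(0))+r(\theta,w)\,k_{\theta w},\qquad r(\theta,w):=|k_\theta(I_w)|\asymp|I_w|,
\end{equation}
and $r(\theta,ww')=r(\theta,w)\,r(\theta w,w')$.

A \emph{holonomy} of $\cS$ is a map $Y=k_{\tilde\theta}\circ k_\theta^{-1}$, where the pasts $\theta,\tilde\theta$ have different last letters. The holonomies form a compact subset of $C^\infty(I)$. For $z\in I$ and $\lambda\ge0$ put
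$$
J(Y,z,\lambda)=\Big(\lambda^{j-1}\frac{Y^{(j)}(z)}{Y'(z)}\Big)_{j\ge2}.
$$
We call $\cS$ \emph{linear} if all its holonomies are affine, and \emph{nowhere linear} if $J(Y,z,1)\ne0$ for every holonomy $Y$ and every $z\in I$.

Let now $\cT=\{\psi_j\}_{j\in E'}$ be a second conformal system. We denote its pasts by $\tau$ and its limit geometries by $l_\tau$, and we use the symbols $I_w$, $r$, $\pi$ for both systems. The systems have a \emph{common holonomy} if $J(Y,z,1)=J(Z,z',\lambda)$ for some holonomies $Y$ of $\cS$ and $Z$ of $\cT$, some $z,z'\in I$ and some $\lambda>0$. This means that $Y$ and $A_1\circ Z\circ A_2$ have the same Taylor series at $z$, for some increasing affine maps $A_1,A_2$.

\begin{dfn}\label{d-indep}
The systems $\cS$ and $\cT$ are \emph{independent} if one of the following holds:
\begin{itemize}
\item[(a)] both are nowhere linear, and they have no common holonomy;
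\item[(b)] one is linear and the other is nowhere linear;
\item[(c)] $\cS=\{(x+i)/p\}_{0\le i<p}$ and $\cT=\{(x+j)/q\}_{0\le j<q}$, with $\log p/\log q\notin\Q$.
\end{itemize}
\end{dfn}

The next lemma says that a bounded number of points on a curve $k_\theta(x)=A(l_\tau(y))$, with $A$ affine, determine a long final segment of $\tau$.

\begin{lem}\label{l-curve}
Assume (a), or (b) with $\cT$ nowhere linear, and let $0<c<1$. There are an integer $R\ge2$ and constants $\ell_0,C>0$ with the following property. Let $A,\tilde A$ be affine maps with slopes in $[c,1/c]$, and let $0<\e\le\ell/C$. Suppose that $R+3$ points $(x^i,y^i)\in I^2$ satisfy $\ell\le|y^i-y^j|\le\ell_0$ for $i\ne j$, and that
$$
|k_\theta(x^i)-A(l_\tau(y^i))|\le\e,\qquad|k_{\tilde\theta}(x^i)-\tilde A(l_{\tilde\tau}(y^i))|\le\e\qquad\text{for all } i.
$$
Then either $\tau=\tilde\tau$, or their longest common final segment $w$ satisfies $|I_w|\le C\e^{1/R}/\ell$.
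\end{lem}

\begin{proof}
Consider all holonomies $Y$ of $\cS$ and $Z$ of $\cT$, all $z,z'\in I$, and all $\lambda_1,\lambda_2\ge0$ with $\max\{\lambda_1,\lambda_2\}=1$. In case (b) we allow only $\lambda_1=0$. By assumption, $J(Y,z,\lambda_1)\ne J(Z,z',\lambda_2)$. By compactness there are $R\ge2$ and $\kappa>0$ such that always
\begin{equation}\label{finite-order}
\max_{2\le j\le R}\Big|\lambda_1^{j-1}\frac{Y^{(j)}(z)}{Y'(z)}-\lambda_2^{j-1}\frac{Z^{(j)}(z')}{Z'(z')}\Big|\ge\kappa .
\end{equation}
From now on implied constants depend only on $R$, $c$ and the systems.

Put $z^i=l_\tau(y^i)$. Discard the smallest and the largest of these points, and let $K$ be the convex hull of the remaining $R+1$. Since $\e\le\ell/C$, we have $A(K)\subset I$ if $C$ is large. On $K$ define
$$
U=k_{\tilde\theta}\circ k_\theta^{-1}\circ A,\qquad V=\tilde A\circ l_{\tilde\tau}\circ l_\tau^{-1},\qquad\Delta=U-V.
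$$
Then $U',V'\asymp1$, and $\Delta(z^i)=O(\e)$ at the remaining points.

Suppose $\tau\ne\tilde\tau$. By \eqref{cocycle}, $V=B_1\circ Z\circ B_2$, where $Z$ is a holonomy of $\cT$, the maps $B_1,B_2$ are affine, and $B_2$ has slope $\lambda_2\asymp|I_w|$. If $\theta=\tilde\theta$ or $\cS$ is linear, then $U$ is affine and we put $\lambda_1=0$. Otherwise $U$ has a similar form, with an inner slope $0<\lambda_1=O(1)$. Let $\lambda=\max\{\lambda_1,\lambda_2\}$. Then $U^{(j)},V^{(j)}=O(\lambda^{j-1})$ for $1\le j\le R+1$. Consequently
$$
\Big|\frac{U^{(j)}}{U'}-\frac{V^{(j)}}{V'}\Big|=O\big(|\Delta^{(j)}|+\lambda^{j-1}|\Delta'|\big).
$$
So \eqref{finite-order}, applied to $\lambda_1/\lambda$ and $\lambda_2/\lambda$, gives at every point of $K$
\begin{equation}\label{lower}
\kappa=O\Big(\max_{1\le j\le R}\lambda^{1-j}|\Delta^{(j)}|\Big).
\end{equation}
By the mean value theorem for divided differences, for each $j\le R$ there is a point of $K$ at which $\Delta^{(j)}=O(\e\ell^{-j})$. As $|K|=O(\ell_0)$ and $\Delta^{(j+1)}=O(\lambda^j)$, we get $\Delta^{(j)}=O(\e\ell^{-j}+\lambda^j\ell_0)$ on all of $K$. Now \eqref{lower} yields $\kappa=O(\e(\lambda\ell)^{-R}+\ell_0)$. If $\ell_0$ is small enough, then $\lambda^R=O(\e\ell^{-R})$, and the lemma follows.
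\end{proof}

\section{The Synchronized Natural Extension}\label{s-extension}

We keep the two systems $\cS$ and $\cT$. Fix $c>0$ smaller than $1/2$ and than all the numbers $r(\theta,i)$ and $r(\tau,j)$, where $i\in E$, $j\in E'$. We read the letters of both systems at such speeds that the cylinders shrink, on average, by the factor $2$ at each step.

\begin{dfn}
Let $\Omega$ be the set of sequences $\omega=(u_n,v_n,a_n,b_n)_{n\in\Z}$ of the following kind. The $u_n$ and $v_n$ are finite words, possibly empty, over $E$ and $E'$ respectively. The concatenations $\theta_n=\ldots u_{n-1}u_n$ and $\tau_n=\ldots v_{n-1}v_n$ are infinite. The numbers $a_n,b_n$ lie in $[c,1]$, and
\begin{equation}\label{sync}
a_n=2a_{n-1}\,r(\theta_{n-1},u_n),\qquad b_n=2b_{n-1}\,r(\tau_{n-1},v_n).
\end{equation}
With the left shift $\sigma$, we call $\Omega$ the \emph{synchronized natural extension} of $\cS$ and $\cT$.
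\end{dfn}

By \eqref{sync} the words have bounded length, and the runs of empty words have bounded length. So $\Omega$ is compact and $\sigma$ is a homeomorphism. Also
\begin{equation}\label{size}
|I_{u_1\ldots u_n}|\asymp|I_{v_1\ldots v_n}|\asymp2^{-n}.
\end{equation}
Let $\cF_n$ be generated by the coordinates with index at most $n$, and let $\cE$ be the finite partition according to $(u_0,v_0)$. Then $\cF_n=\cF_{n-1}\vee\cE_n$. Define the continuous functions
$$
x=\pi(u_1u_2\ldots),\quad y=\pi(v_1v_2\ldots),\quad\xi=a_0k_{\theta_0}(x),\quad\eta=b_0l_{\tau_0}(y),\quad t=\xi-\eta .
$$
From \eqref{cocycle} and \eqref{sync} we obtain
\begin{equation}\label{xi}
\xi=a_0k_{\theta_0}\big(\varphi_{u_1\ldots u_n}(0)\big)+2^{-n}\,\xi\circ\sigma^n,
\end{equation}
and likewise for $\eta$. When the past $\cF_0$ is given, the level sets of $t$ are curves in the $(x,y)$-plane, which we call the \emph{fibers}.

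Let $\PP$ be an ergodic measure on $\Omega$. By \eqref{xi}, the functions $\xi,\eta,t$ are stationary expansions with respect to $(\cF_n)$. The sequence $\cF_n\vee t_n$ is increasing as well, and $\xi,\eta$ are stationary expansions with respect to it. So Lemma \ref{l-dim} defines the \emph{fiber dimension} and the \emph{transverse dimension},
$$
\dfib(\PP)=\dim(\xi\,|\,\cF_0\vee t)=\dim(\eta\,|\,\cF_0\vee t),\qquad\dtr(\PP)=\dim(t\,|\,\cF_0).
$$

Every invariant measure $\PP$ on $\Omega$ has a marginal in each system. Let $\mathbf u\in E^\Z$ be the concatenation of all the $u_n$, with $\theta_0$ occupying the non-positive places, and let $S$ be the shift of $E^\Z$. Let $\hat\mu_\PP$ be the normalization of
\begin{equation}\label{marginal}
\int_\Omega\ \sum_{0\le i<|u_1|}\delta_{S^i\mathbf u}\ d\PP .
\end{equation}
This measure is $S$-invariant, since $\mathbf u\circ\sigma=S^{|u_1|}\mathbf u$, and it depends continuously on $\PP$. Let $\mu_\PP$ be its image in $I$ under the coding of the positive places. Define $\hat\nu_\PP$ and $\nu_\PP$ in the same way for $\cT$. Note that $\mu_\PP$ is an average, with positive weights, of the marginals of the ergodic components of $\PP$, and the same holds for $\nu_\PP$.

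\begin{lem}\label{l-marginals}
Let $\PP$ be ergodic. Then $\hat\mu_\PP$ is ergodic, and the law of $\mathbf u$ is at most a constant times $\hat\mu_\PP$. The same holds for $\cT$. Moreover
$$
\dfib(\PP)\le\min\{\HD(\mu_\PP),\HD(\nu_\PP)\},\qquad\dfib(\PP)+\dtr(\PP)\le\HD(\mu_\PP)+\HD(\nu_\PP).
$$
\end{lem}

\begin{proof}
By the ergodic theorem, $\mathbf u$ is almost surely generic for $\hat\mu_\PP$. Hence $\hat\mu_\PP$-almost every sequence is generic for $\hat\mu_\PP$, which means ergodicity. We have $\mathbf u=\mathbf u\circ\sigma^j$, where $j\ge0$ is the least index with $u_{j+1}$ non-empty. Since $j$ is bounded, the law of $\mathbf u$ is dominated by a multiple of \eqref{marginal}.

So the law of $x$ is exact dimensional, with dimension $\HD(\mu_\PP)$. As $H([\xi]_n|\cF_0)\le H([x]_n)+O(1)$, we get $\dim(\xi|\cF_0)\le\HD(\mu_\PP)$. Likewise $\dim(\eta|\cF_0)\le\HD(\nu_\PP)$. This gives the first inequality. The second follows from
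$$
H([t]_n\,|\,\cF_0)+H([\xi]_n\,|\,\cF_0\vee t)\le H([t]_n\vee[\xi]_n\,|\,\cF_0)\le H([\xi]_n\,|\,\cF_0)+H([\eta]_n\,|\,\cF_0)+O(1).\qedhere
$$
\end{proof}

\begin{lem}[The past and the future are almost independent]\label{l-indep}
Let $\PP$ be invariant, and let $\cQ$ be a finite partition refining $\cE$. Then, as $N-n\to\infty$,
$$
H(\cQ_n^N)-H(\cQ_n^N\,|\,\cF_n)=o(N-n).
$$
\end{lem}

\begin{proof}
Put $h_0=H(\cE_1|\cF_0)$. Then $H(\cQ_n^N|\cF_n)\ge H(\cE_n^N|\cF_n)=(N-n)h_0$. So it is enough to prove that the entropy $h_\PP(\sigma)$ is at most $h_0$.

Fix $m\ge1$, and let $\cR^k=\cE_{-m}^0\vee[\log a_0]_k\vee[\log b_0]_k$ and $\cG^k=\bigvee_{j\le0}\cR^k_{jm}$. As $k\to\infty$, the $\sigma$-algebras $\cG^k$ increase to $\cF_0$, and $h_\PP(\sigma^m,\cR^k)$ tends to $m\,h_\PP(\sigma)$. The differences $\log a_m-\log a_0$ and $\log b_m-\log b_0$ are functions of the words with index at most $m$. Hence
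$$
h_\PP(\sigma^m,\cR^k)=H(\cR^k_m\,|\,\cG^k)\le H(\cE_0^m\,|\,\cG^k)+2 .
$$
Letting $k\to\infty$ gives $m\,h_\PP(\sigma)\le mh_0+2$, and $m$ is arbitrary.
\end{proof}

\section{Dimension of Conditional Measures on Fibers}\label{s-fibers}

We can now prove the estimate on which all our results rest.

\begin{thm}[Dimension of conditional measures]\label{t-fiber}
Let $\cS$ and $\cT$ be independent, and let $\PP$ be an ergodic measure on $\Omega$. If $\dfib(\PP)>0$, then $\dtr(\PP)=1$. Consequently
$$
\dfib(\PP)\le\max\{0,\ \HD(\mu_\PP)+\HD(\nu_\PP)-1\}.
$$
\end{thm}

\begin{proof}
The last assertion follows from the first and Lemma \ref{l-marginals}. Suppose, for a contradiction, that $d:=\dfib(\PP)>0$ and $\dtr(\PP)<1$. By symmetry, in case (b) of Definition \ref{d-indep} we may assume that $\cT$ is the nowhere linear system. In cases (a) and (b) take $R,\ell_0$ from Lemma \ref{l-curve}. In case (c) put $R=\ell_0=1$.

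Let $n$ be large and $N\ge2Rn$. By a \emph{configuration} we mean a list of $R+3$ points $(x^i,y^i)\in I^2$ with $2^{-n}\le|y^i-y^j|\le\ell_0$ for $i\ne j$. We say that $\omega\in\Omega$ \emph{fits} the configuration if
\begin{equation}\label{fit}
\big|a_0k_{\theta_0}(x^i)-b_0l_{\tau_0}(y^i)-t(\omega)\big|\le2^{1-N}\qquad\text{for all } i .
\end{equation}

\medskip
\noindent\textbf{Claim 1.} \emph{There are $c_1>0$ and finite-valued $\cF_0$-measurable functions $X_N$ with the following properties.
\begin{itemize}
\item[(i)] On the set of $\omega$ fitting a given configuration, $X_N$ takes $O(1)$ values.
\item[(ii)] With probability tending to $1$, $X_N$ takes a value whose probability is at most $2^{-c_1N}$.
\end{itemize}}

In cases (a) and (b), apply Lemma \ref{l-curve} with $\ell=2^{-n}$ and $\e=2^{1-N}/c$. If two points of $\Omega$ fit the same configuration, then their pasts $\tau_0$ have a common final segment $w$ with $|I_w|=O(2^{-N/(2R)})$. So $|w|\ge c_2N$ for a constant $c_2>0$. Let $X_N$ consist of the last $\lfloor c_2N\rfloor$ letters of $\tau_0$. Then (i) holds. By Lemma \ref{l-marginals}, $\HD(\nu_\PP)\ge d>0$, so the ergodic measure $\hat\nu_\PP$ has positive entropy. Now (ii) follows from the Shannon--McMillan--Breiman theorem and the domination in Lemma \ref{l-marginals}.

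In case (c) all limit geometries are the identity. Two of the inequalities \eqref{fit} determine $b_0/a_0$ up to $O(2^{n-N})$. So (i) holds for $X_N=[\log(a_0/b_0)]_{\lfloor N/2\rfloor}$. Let $\zeta=\log(a_0/b_0)$ modulo $\log q$. By \eqref{sync}, $\zeta\circ\sigma=\zeta-|u_1|\log p$. Hence the measure $\int\sum_{0\le i<|u_1|}\delta_{\zeta-i\log p}\,d\PP$ is invariant under an irrational rotation, and is a multiple of Lebesgue measure. As in Lemma \ref{l-marginals}, a multiple of it dominates the law of $\zeta$. This gives (ii), and Claim 1 is proved.

\medskip
Fix an integer $K\ge2R$ with $c_1K\ge4(R+4)$, and from now on let $N=Kn$. Let $\cQ$ be the partition given by Theorem \ref{t-hidden} for $\e=d/(4K)$. Refining it preserves the conclusion, so we may assume that it refines $\cE$.

Let $W=(u_1\ldots u_n,\,v_1\ldots v_n)$ be the pair of concatenated words. By \eqref{size} and Observation \ref{o-count}, it takes $O(4^n)$ values. To an atom of $\cQ_n^N$ and a value $(w,w')$ of $W$ we associate the point
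\begin{equation}\label{point}
\big(\varphi_{w\,u_{n+1}\ldots u_N}(0),\ \psi_{w'v_{n+1}\ldots v_N}(0)\big)\in I^2 .
\end{equation}
Call a configuration \emph{cheap} for this atom if all its points have this form. For each atom there are $O(4^{(R+3)n})$ cheap configurations.

\medskip
\noindent\textbf{Claim 2.} \emph{For large $n$, with probability at least $d/5$, the point $\omega$ fits a configuration which is cheap for its own atom of $\cQ_n^N$.}

\medskip
By \eqref{xi}, $\cF_0$ and $W$ determine $\xi$ up to $2^{-n}$. So
$$
H(W\,|\,\cF_0\vee[t]_n)\ge H([\xi]_n\,|\,\cF_0\vee t)-O(1)=dn-o(n).
$$
Conditioning further on $\cQ_n^N$ lowers the left side by
$$
H(\cQ_n^N\,|\,\cF_0\vee[t]_n)-H(\cQ_n^N\,|\,\cF_0\vee[t]_n\vee W)\le H(\cQ_n^N)-H(\cQ_n^N\,|\,\cF_n)+O(1),
$$
because $W$ is $\cF_n$-measurable and $[t]_n$ takes at most three values given $\cF_n$. By Lemma \ref{l-indep} this loss is $o(n)$. Conditioning next on $[t]_N$ lowers it by at most $\e N=dn/4$, by Theorem \ref{t-hidden}. Therefore, with $\cG=\cF_0\vee\cQ_n^N\vee[t]_N$,
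$$
H(W\,|\,\cG)\ge dn/2\qquad\text{for large } n .
$$
Since $W$ takes $O(4^n)$ values, it follows that with probability at least $d/5$ the conditional law of $W$ given $\cG$ has more than $n$ atoms.

Consider a typical $\omega$ in this event, and let $(w,w')$ be one of those atoms. There is $\tilde\omega\in\Omega$ which lies in the same atom of $\cG$ as $\omega$ and has $W(\tilde\omega)=(w,w')$. Let $(x^*,y^*)$ be the point \eqref{point}. By \eqref{xi} applied to $\tilde\omega$,
$$
a_0k_{\theta_0}(x^*)-b_0l_{\tau_0}(y^*)=t(\tilde\omega)-2^{-N}t_N(\tilde\omega).
$$
So $(x^*,y^*)$ satisfies the inequality in \eqref{fit}. In particular, if $y^*$ is confined to an interval of length $2^{-n}$, then $x^*$ is confined to an interval of length $O(2^{-n})$. By Observation \ref{o-count}, only $O(1)$ of the pairs $(w,w')$ have $y^*$ in a given interval of length $2^{-n}$. We have more than $n$ pairs. So for large $n$ we can select $R+3$ of them whose points $y^*$ are $2^{-n}$-separated and lie in an interval of length $\ell_0$. This proves Claim 2.

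\medskip
By Claim 1(i) and the choice of $K$, to each atom of $\cQ_n^N$ we can attach a list of at most $2^{c_1N/2}$ values of $X_N$, containing all values taken by points which fit a cheap configuration. Consider the event that $X_N$ belongs to the list of the current atom and takes a value of probability at most $2^{-c_1N}$. By Claims 1(ii) and 2, its probability is at least $d/6$ for large $n$. If $X_N$ and $\cQ_n^N$ were independent, with the same marginals, its probability would be at most $2^{-c_1N/2}$. Mutual information is the relative entropy of the joint law with respect to the product law, and it can only decrease when we retain just this event and its complement. Hence
$$
H(\cQ_n^N)-H(\cQ_n^N\,|\,X_N)\ge\frac d6\cdot\frac{c_1N}2-1 .
$$
But $X_N$ is $\cF_n$-measurable, so the left side is $o(N)$ by Lemma \ref{l-indep}. This contradiction completes the proof.
\end{proof}

\section{The Intersection Inequality}\label{s-intersections}

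In this section $J\subset I$ is a compact interval and $h:J\to I$ is a $C^1$ map with $h'>0$. We first turn large subsets of the graph of $h$ into measures on $\Omega$ with large fiber dimension. This is a version of the construction in \cite{Fu}. For a code $\mathbf i=i_1i_2\ldots$, an \emph{empirical measure at scale $2^{-N}$} is a measure
$$
\frac1n\sum_{j=0}^{n-1}\delta_{\pi(S^j\mathbf i)},\qquad\text{where }\ |I_{i_1\ldots i_n}|\asymp2^{-N}.
$$
The comparability constants depend only on the systems and on $h$. Note that $n\asymp N$, and that $\mathbf i$ and $N$ determine $n$ up to $O(1)$.

\begin{prop}\label{p-magnify}
Let $N$ run through an infinite set of integers, and let $D_N\subset J$ be $2^{-N}$-separated sets with $\liminf N^{-1}\log\#D_N\ge s$. Suppose that every $z\in D_N$ is given together with an $\cS$-code of $z$ and a $\cT$-code of $h(z)$. If the constant $c$ is small enough, then there is an invariant measure $\PP$ on $\Omega$, with ergodic decomposition $\PP=\int\PP_\omega\,d\PP(\omega)$, such that:
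\begin{itemize}
\item[(1)] $\int\dfib(\PP_\omega)\,d\PP(\omega)\ge s$;
\item[(2)] along a subsequence, $\mu_\PP$ and $\nu_\PP$ are limits of convex combinations of empirical measures at scale $2^{-N}$ of the given $\cS$-codes and $\cT$-codes, respectively.
\end{itemize}
\end{prop}

\begin{proof}
At the cost of a factor $N$ in its cardinality, we may assume that $D_N$ lies in an interval $J_N\subset J$ of length at most $1/N$. Fix pasts $\theta_0,\tau_0$. If $c$ is small, depending on $h$, we can choose $a_0,b_0\in[c,1]$ so that the derivative of
\begin{equation}\label{flat}
z\longmapsto a_0k_{\theta_0}(z)-b_0l_{\tau_0}(h(z))
\end{equation}
vanishes at a point of $J_N$. This derivative is then $o(1)$ on $J_N$, as $N\to\infty$.

We attach to each $z\in D_N$ a point $\omega(z)\in\Omega$. For $n=1,2,\ldots$, let $u_n$ be the shortest next block of the code of $z$ for which \eqref{sync} gives $a_n\le1$. For $n=0,-1,\ldots$, let $u_n$ be the shortest final block of $\theta_n$ for which \eqref{sync} gives $a_{n-1}\ge c$. By the choice of $c$, all $a_n$ lie in $[c,1]$. Define $v_n,b_n$ likewise from the code of $h(z)$. Take $z$ uniformly distributed in $D_N$, and let $\PP_N$ be the average over $0\le n<N$ of the laws of $\sigma^n\omega(z)$. Let $\PP$ be a limit point of the $\PP_N$. It is invariant, and (2) follows from the continuity of \eqref{marginal}.

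Let $W_n$ be the list of the words $u_j,v_j$ with $1\le j\le n$, regarded as a function of the random point $z$. It determines all the coordinates of $\omega(z)$ with index at most $n$. It is itself determined by the two concatenated words. So by \eqref{size} and Observation \ref{o-count}, it takes $O(1)$ values given $[z]_n$. By \eqref{xi}, for every $m\ge1$,
\begin{equation}\label{local}
H([\xi\circ\sigma^n]_m\,|\,W_n)\ge H([z]_{n+m})-H([z]_n)-O(1).
\end{equation}
Given $W_n$, the point $z$ ranges in an interval of length $O(2^{-n})$, and $t_n$ equals $2^n$ times the function \eqref{flat}, plus a constant. So given $W_n$, the value $t_n$ varies by $o(1)$, uniformly in $n$.

Let $\cR$ be the join of a finite $\cF_0$-measurable partition with a partition of the range of $t$ into finitely many intervals, all the atoms having $\PP$-null boundary. For large $N$, the atom of $\cR$ containing $\sigma^n\omega(z)$ takes at most two values given $W_n$. By concavity and \eqref{local},
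$$
H_{\PP_N}([\xi]_m\,|\,\cR)\ge\frac1N\sum_{n<N}\big(H([z]_{n+m})-H([z]_n)\big)-O(1)\ge\frac mN\big(\log\#D_N-m-1\big)-O(1),
$$
where $O(1)$ depends neither on $m$ nor on $\cR$. At a further cost $O(1)$, we may translate the dyadic grid so that the atoms of $[\xi]_m$ have $\PP$-null boundary. Passing to the limit in $N$, and then letting $\cR$ increase to $\cF_0\vee t$, we get
$$
H_\PP([\xi]_m\,|\,\cF_0\vee t)\ge sm-O(1).
$$
The invariant sets belong to $\cF_0$ modulo $\PP$, because the backward Birkhoff averages of a function of finitely many coordinates have an $\cF_0$-measurable limit. So the left side is the integral of the same quantity over the ergodic components. Dividing by $m$ and using bounded convergence gives (1).
\end{proof}

\begin{thm}[Intersection inequality for independent systems]\label{t-sets}
Let $\cS$ and $\cT$ be independent conformal systems. Let $A=\pi(\Sigma)$ and $B=\pi(\Sigma')$, where $\Sigma\subset E^\N$ and $\Sigma'\subset E'^\N$ are closed and are mapped into themselves by the shift. Then, for every $C^1$ map $h:J\to I$ with $h'>0$,
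$$
\BD\big(h(A\cap J)\cap B\big)\le\max\{0,\ \HD(A)+\HD(B)-1\}.
$$
\end{thm}

\begin{proof}
Let $s$ be the left side. There are sets $D_N\subset A\cap h^{-1}(B)$ as in Proposition \ref{p-magnify}, with codes in $\Sigma$ and $\Sigma'$. By (2), the measures $\mu_\PP$ and $\nu_\PP$ are carried by $A$ and $B$, and so are the marginals of almost all ergodic components of $\PP$. Now apply (1) and Theorem \ref{t-fiber}.
\end{proof}

\section{Real-Analytic Expanding Endomorphisms}\label{s-circle}

By an \emph{expanding endomorphism} we mean a smooth map $f:\T\to\T$ with $f'>1$. A set $A$ is $f$-invariant if $f(A)\subset A$. Let $f$ be real-analytic, of degree $p$. We call it \emph{linearizable} if it is analytically conjugate to $x\mapsto px$. After conjugating by a rotation, $f$ has a lift $F:\R\to\R$ with $F(0)=0$. The inverse branches $\varphi_i(x)=F^{-1}(x+i)$, $0\le i<p$, form a conformal system $\cS_f$.

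We identify the past $\theta=\ldots i_{-1}i_0$ with the element $\sum_ni_{-n}p^n$ of the compact group $\Z_p=\varprojlim\Z/p^n\Z$. If $w$ consists of the last $n$ letters of $\theta$, then $\varphi_w(x)=F^{-n}(x+j)$, where $0\le j<p^n$ and $j\equiv\theta$ modulo $p^n$. These maps are defined on all of $\R$, and they contract a thin complex strip. So each $k_\theta$ extends to an increasing real-analytic map of $\R$.

Write $k\sim\tilde k$ if $k=A\circ\tilde k$ for an increasing affine map $A$, and let $\cK_f$ be the set of maps equivalent to some $k_\theta$. The following properties come directly from the definition and from bounded distortion.
\begin{itemize}
\item[(K1)] The functions $\log k'$, $k\in\cK_f$, are uniformly Lipschitz on $\R$, and $\theta\mapsto k_\theta$ is continuous for $C^1$ convergence on compact sets.
\item[(K2)] $k_\theta(\,\cdot+1)\sim k_{\theta+1}$.
\item[(K3)] If $k\in\cK_f$ and $n\ge0$, then $k\circ F^{-n}\in\cK_f$, and $k(F^n(\cdot)-j)\in\cK_f$ for some $j\in\Z$.
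\end{itemize}
The map $F^{-n}(\,\cdot+j)$ sends $[0,1]$ to a very short interval, and $[0,p^n]$, $[-p^n,0]$ to intervals of length $1$. By (K1) and (K3) it follows that $k_\theta(\pm p^n)\to\pm\infty$. So the limit geometries and the holonomies are real-analytic diffeomorphisms of $\R$.

Up to an additive constant, $\log k_\theta'(x)$ equals $-\sum_{n\ge1}\big(\log F'(\varphi_{w_n}(x))-\log F'(\varphi_{w_n}(0))\big)$, where $w_n$ consists of the last $n$ letters of $\theta$. By \cite[Theorem 1.1]{GS}, these sums are different functions for different pasts, unless $\log f'$ is analytically cohomologous to a constant, in which case $f$ is linearizable. In our language this reads as follows.

\begin{thm}[Gao and Shen]\label{t-GS}
If $f$ is not linearizable, then $k_\theta\not\sim k_{\tilde\theta}$ whenever $\theta\ne\tilde\theta$. In particular, by analyticity, $\cS_f$ is nowhere linear.
\end{thm}

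Let $g$ be a second real-analytic expanding endomorphism, with degree $q$, lift $G$ and limit geometries $l_\tau$. Let $L_f$ be the homeomorphism of $\R$ with $L_f\circ F=pL_f$ and $L_f(x+1)=L_f(x)+1$, and define $L_g$ likewise. Call $\phi:\R\to\R$ \emph{admissible} if $l\circ\phi=k$ for some $k\in\cK_f$ and $l\in\cK_g$, and put
$$
\bar\phi=L_g\circ\phi\circ L_f^{-1}.
$$
An admissible map is an increasing real-analytic diffeomorphism. By (K2) and (K3), admissibility is preserved by the following operations on $\bar\phi$, where $a,b\ge0$ are integers:
\begin{itemize}
\item[(O1)] composing on either side with an integer translation;
\item[(O2)] passing to $x\mapsto q^b\bar\phi(p^{-a}x)$;
\item[(O3)] passing to $x\mapsto q^{-b}\big(\bar\phi(p^ax-i)+j\big)$, for suitable integers $i,j$.
\end{itemize}
An \emph{$M$-quasi-isometry} is a homeomorphism $\phi$ of $\R$ such that both $\phi$ and $\phi^{-1}$ map every interval of length $\rho$ to an interval of length at most $M\rho+M$.

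\begin{lem}\label{l-compact}
The admissible maps $\phi$ for which $\bar\phi$ is an $M$-quasi-isometry are bi-Lipschitz, with a constant depending only on $M$, $f$ and $g$. Every sequence of them with $\phi(0)$ bounded has a subsequence converging locally uniformly to an admissible map.
\end{lem}

\begin{proof}
The maps $L_f,L_g$ are at bounded distance from the identity. So $\phi$ maps every unit interval to an interval of bounded length. By (K1), $\phi=l^{-1}\circ k$ has bounded distortion on that unit interval, and hence $\phi'$ is bounded. The same applies to $\phi^{-1}$. For the second assertion, use the Arzel\`a--Ascoli theorem and pass to the limit in the relations $l_{\tau_n}\circ\phi_n\sim k_{\theta_n}$.
\end{proof}

Recall the definition \eqref{comm} of commensurability. It is not affected by conjugating either map with a real-analytic diffeomorphism of $\T$, and it implies that $\log p/\log q$ is rational. The next proof uses magnification at a point of differentiability, a classical device in rigidity theory.

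\begin{thm}[Rigidity of holonomies]\label{t-rigid}
If neither $f$ nor $g$ is linearizable, and the systems $\cS_f$ and $\cS_g$ have a common holonomy, then $f$ and $g$ are commensurable.
\end{thm}

\begin{proof}
\emph{Step 1: there is an admissible quasi-isometry.} By analyticity,
$$
k_{\tilde\theta}\circ k_\theta^{-1}=A_1\circ l_{\tilde\tau}\circ l_\tau^{-1}\circ A_2\qquad\text{on all of }\R,
$$
where $A_1,A_2$ are increasing affine maps, $\theta\not\equiv\tilde\theta$ modulo $p$, and $\tau\not\equiv\tilde\tau$ modulo $q$. The map $\phi=l_\tau^{-1}\circ A_2\circ k_\theta$ satisfies both $l_\tau\circ\phi\sim k_\theta$ and $l_{\tilde\tau}\circ\phi\sim k_{\tilde\theta}$. So it is admissible, and
$$
U=V\circ\phi+\text{const},\qquad\text{where }\ U=\log(k_{\tilde\theta}'/k_\theta'),\quad V=\log(l_{\tilde\tau}'/l_\tau').
$$
By (K1), $U$ and $V$ are Lipschitz. By (K2), the oscillation of $V$ on $[j,j+1]$, $j\in\Z$, equals the oscillation of $\log(l'_{\tilde\tau+j}/l'_{\tau+j})$ on $I$. The pasts $\tau+j$ and $\tilde\tau+j$ have different last letters. So by Theorem \ref{t-GS} and compactness, this oscillation is bounded below by a positive constant. It follows that the $\phi$-preimage of any interval of length $2$ has length bounded below. The same holds for $\phi^{-1}$, by symmetry. Thus $\phi$, and hence $\bar\phi$, is a quasi-isometry.

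\medskip
\emph{Step 2: there is an admissible map with $\bar\phi$ affine.} For each $a$ choose $b$ with $1\le q^b/p^a<q$. Apply (O3), and then (O1) to keep the value at $0$ bounded. The resulting maps are quasi-isometries with bounded multiplicative constants, and with additive constants tending to $0$ as $a\to\infty$. Lemma \ref{l-compact} gives an admissible limit, again denoted $\phi$, for which $\bar\phi$ is bi-Lipschitz.

Let $z$ be a point where $\bar\phi$ is differentiable. By (O1) and (O2), the maps $x\mapsto q^b\bar\phi\big(p^{-a}(x+\lfloor p^az\rfloor)\big)-j_a$, with $j_a\in\Z$, come from admissible maps. For suitable $j_a$, a subsequence converges to an increasing affine map. By Lemma \ref{l-compact} we obtain an admissible $\phi$ with
$$
\bar\phi(x)=\rho x+s_0,\qquad\rho>0 .
$$

\medskip
\emph{Step 3: translations.} For $s\in\R$ let $R_s=L_g^{-1}\circ(L_g+s)$. We claim that the maps $R_s$ cannot be uniformly Lipschitz for a dense set of $s$. Otherwise, by continuity, they are uniformly Lipschitz for all $s$. Then for every $n$ the intervals $L_g^{-1}([s,s+1/n])$ have uniformly comparable lengths. As $n$ of them tile a unit interval, these lengths are comparable to $1/n$. So $L_g$ is bi-Lipschitz. By the theorem of Shub and Sullivan \cite{SS}, real-analytic expanding circle maps which are conjugate in an absolutely continuous way are analytically conjugate. Hence $g$ is linearizable, contrary to the assumption.

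Let $\Lambda$ be the set of $s$ such that $\cK_g\circ R_s$ meets $\cK_g$. For $s\in\Lambda$, the set of $\tau$ with $l_\tau\circ R_s\in\cK_g$ is non-empty and closed. By (K2) it is invariant under $\tau\mapsto\tau+1$, since $R_s$ commutes with integer translations. So it is all of $\Z_q$. It follows that $\Lambda$ is a group containing $\Z$. By Lemma \ref{l-compact} for the pair $(g,g)$, the maps $R_s$, $s\in\Lambda$, are uniformly Lipschitz. So $\Lambda$ is not dense, and therefore $\Lambda\subset\Q$.

\medskip
\emph{Step 4: conclusion.} The map $\phi$ from Step 2 is bi-Lipschitz, and $R_{j\rho}=\phi\circ(\phi^{-1}+j)$ for $j\in\Z$. So the maps $R_s$, $s\in\Z+\rho\Z$, are uniformly Lipschitz. By Step 3, $\rho$ is rational. This applies to every admissible map with $\bar\phi$ affine. By (O1), (O2) and Lemma \ref{l-compact}, every positive limit of numbers $\rho q^b/p^a$ is the slope of such a map. Hence $\log p/\log q$ is rational. Fix $a,b\ge1$ with $p^a=q^b=:D$, and write $\rho=n/m$ with positive integers $m,n$.

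The maps $\phi_j=G^{bj}\circ\phi\circ F^{-aj}$, $j\ge0$, are admissible, and $\bar\phi_j(x)=\rho x+D^js_0$. So $\phi_j(x+m)=\phi_j(x)+n$. The set
$$
\Theta_j=\{\theta\in\Z_p:\ k_\theta\in\cK_g\circ\phi_j\}
$$
is non-empty, closed and, by (K2), invariant under $\theta\mapsto\theta+m$. It thus contains a coset of $m\Z_p$, a subgroup of finite index. So $\Theta_i$ meets $\Theta_j$ for some $i<j$. Since $\phi_j\circ\phi_i^{-1}=R_{(D^j-D^i)s_0}$, this means that $(D^j-D^i)s_0\in\Lambda$. Hence $s_0$ is rational.

We can therefore choose $i<j$ such that $\nu:=(D^j-D^i)s_0$ is an integer. Then
$$
G^{b(j-i)}\circ\phi_i\circ F^{-a(j-i)}=\phi_j=\phi_i+\nu .
$$
So $\phi_i$ conjugates $F^{a(j-i)}$ to $G^{b(j-i)}-\nu$, and it satisfies \eqref{comm}.
\end{proof}

\begin{cor}\label{c-indep}
If $f$ and $g$ are not commensurable, then after real-analytic changes of coordinates the systems $\cS_f$ and $\cS_g$ are independent.
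\end{cor}

\begin{proof}
Conjugate each linearizable map to its linear model. If both maps are now linear, their degrees are multiplicatively independent, and case (c) of Definition \ref{d-indep} holds. If exactly one is linear, case (b) holds by Theorem \ref{t-GS}. Otherwise case (a) holds, by Theorems \ref{t-GS} and \ref{t-rigid}.
\end{proof}

We arrive at our main result.

\begin{thm}[Furstenberg's inequality for nonlinear maps]\label{t-main}
For real-analytic expanding endomorphisms $f,g$ of the circle, the following are equivalent.
\begin{itemize}
\item[(1)] The maps $f$ and $g$ are not commensurable.
\item[(2)] For every closed $f$-invariant set $A$, every closed $g$-invariant set $B$, and every $C^1$ diffeomorphism $h$ from a closed arc $J\subset\T$ onto an arc,
$$
\BD\big(h(A\cap J)\cap B\big)\le\max\{0,\ \HD(A)+\HD(B)-1\}.
$$
\end{itemize}
\end{thm}

\begin{proof}
Assume (1). Conjugating $g$ by $y\mapsto-y$ if necessary, we may assume that $h$ is increasing. By Corollary \ref{c-indep} we may assume that $\cS_f$ and $\cS_g$ are independent. Cutting $J$ at $0$ and at $h^{-1}(0)$, we may regard $h$ as a map between subintervals of $I$. Now apply Theorem \ref{t-sets} to the sets of all codes of points of $A$ and of $B$.

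Conversely, suppose that $\phi$ satisfies \eqref{comm} and conjugates a lift $\tilde F$ of $f^a$ to a lift of $g^b$. The expanding map induced by $\tilde F$ on $\R/m\Z$ has a closed invariant set of some Hausdorff dimension $0<s<1$. Let $\tilde A\subset\R$ be its preimage. The projection of $\tilde A$ to $\T$, together with its first $a-1$ images under $f$, is a closed $f$-invariant set $A$. In the same way $\phi(\tilde A)$ gives a closed $g$-invariant set $B$. Both have dimension $s$. On a suitable short arc $J$, the map $\phi$ induces a diffeomorphism $h$ for which $h(A\cap J)\cap B$ has dimension $s$. Since $s>\max\{0,2s-1\}$, statement (2) fails.
\end{proof}

The proof shows that (2) holds whenever exactly one of the two maps is linearizable. So such maps are never commensurable.

\begin{rem}
Analyticity cannot be dropped from Theorem \ref{t-main}. Two $C^\infty$ expanding endomorphisms of degrees $3$ and $4$ can share two full branches, and hence an invariant Cantor set of dimension between $0$ and $1$.

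However, (2) holds for an open and dense set of pairs of $C^\infty$ expanding endomorphisms. Indeed, case (a) of Definition \ref{d-indep} is equivalent to \eqref{finite-order}, which involves finitely many derivatives and so survives small perturbations. It holds, for both orientations of the second circle, for every analytic pair which is not commensurable and has no linearizable member. Such pairs are dense. This is because commensurability makes the multiplier $f'(0)$ multiplicatively dependent on the multiplier of a periodic point of $g$, and linearizability makes it equal to the degree. These conditions leave only countably many values.
\end{rem}

\section{Generic Points, Host's Theorem and Continued Fractions}\label{s-generic}

In the first three statements of this section, $f$ and $g$ are real-analytic expanding endomorphisms which are not commensurable, and $h$ is a $C^1$ diffeomorphism from a closed arc $J\subset\T$ onto an arc. In the proofs we make the same reductions as in Theorem \ref{t-main}, and we regard measures on $I$ as measures on $\T$.

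For linear maps, Furstenberg \cite{Fu} conjectured that the two orbits of an irrational point cannot both be small, and \cite{Sh}, \cite{Wu} give this outside a set of dimension zero. We obtain the corresponding nonlinear statement.

\begin{cor}\label{c-orbits}
For all $x\in\T$ outside a set of packing dimension zero,
$$
\HD\big(\overline{\{f^n(x):n\ge0\}}\big)+\HD\big(\overline{\{g^n(x):n\ge0\}}\big)\ge1 .
$$
\end{cor}

\begin{proof}
Consider the countable family of sets consisting of all points whose $f$-orbit avoids a given finite union of open arcs with rational endpoints. Every closed $f$-invariant set $A$ is a decreasing intersection of sets $A_n$ from this family. Each $A_n$ carries an ergodic measure of full dimension \cite{GP}. Entropy is upper semicontinuous and the Lyapunov exponent is continuous. So some ergodic component of a limit of these measures has dimension at least $\lim\HD(A_n)$, and hence $\HD(A_n)\to\HD(A)$. The same holds for $g$. Thus the exceptional set is covered by countably many sets $A\cap B$ with $\HD(A)+\HD(B)<1$. By Theorem \ref{t-main}, each of them has upper box dimension zero.
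\end{proof}

For an $f$-invariant measure $\mu$, let $\Gen_f(\mu)$ be the set of $x$ such that $\frac1n\sum_{i<n}\delta_{f^i(x)}\to\mu$. These sets are dense, so Theorem \ref{t-main} says nothing about them. Nevertheless they obey the same bound.

\begin{thm}[Points with prescribed statistics]\label{t-generic}
Let $\mu$ be an ergodic measure of $f$, and let $\nu$ be an ergodic measure of $g$. Then
$$
\HD\big(h(\Gen_f(\mu)\cap J)\cap\Gen_g(\nu)\big)\le\max\{0,\ \HD(\mu)+\HD(\nu)-1\}.
$$
\end{thm}

\begin{proof}
Let $s>0$ be smaller than the left side. By Frostman's lemma, the Borel set $\Gen_f(\mu)\cap h^{-1}(\Gen_g(\nu))$ carries a probability measure giving mass $O(\rho^s)$ to intervals of length $\rho$. By Egorov's theorem, on a subset of positive measure both sequences of empirical measures converge uniformly. This subset contains sets $D_N$ as in Proposition \ref{p-magnify}. The resulting measure $\PP$ has $\mu_\PP=\mu$ and $\nu_\PP=\nu$. As $\mu$ and $\nu$ are ergodic, almost all ergodic components of $\PP$ have these same marginals. Proposition \ref{p-magnify}(1) and Theorem \ref{t-fiber} give $s\le\max\{0,\HD(\mu)+\HD(\nu)-1\}$.
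\end{proof}

Recall that $m_g$ denotes the absolutely continuous invariant probability of $g$. It is the unique equilibrium state of $-\log g'$, and so it is the only ergodic measure of $g$ with dimension $1$; see \cite{PU}.

\begin{thm}[Host's theorem for nonlinear maps]\label{t-host}
Let $\mu$ be an ergodic measure of $f$ with positive entropy. Then $h(x)\in\Gen_g(m_g)$ for $\mu$-almost every $x\in J$.
\end{thm}

\begin{proof}
Put $s=\HD(\mu)>0$, and suppose that the conclusion fails. Then there are a continuous function $\chi$ with $\int\chi\,dm_g=0$, a number $\e>0$, and a set $Z\subset J$ with $\mu(Z)>0$, such that
$$
\limsup_{n\to\infty}\frac1n\sum_{i<n}\chi(g^i(h(x)))>\e\qquad\text{for all } x\in Z.
$$
By Egorov's theorem we may assume that, uniformly on $Z$, the empirical measures for $f$ converge to $\mu$, and $\log\mu(B(x,\rho))/\log\rho\to s$ as $\rho\to0$. We may also assume that $x$ and $h(x)$ have unique codes for all $x\in Z$, since $\mu$ has no atoms.

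Let $n(x,N)$ be the least $n$ for which the $n$-th $\cS_g$-cylinder of $h(x)$ has length at most $2^{-N}$. Let $Z_N$ be the set of $x\in Z$ for which the above average at time $n(x,N)$ exceeds $\e$. The sequence $n(x,N)$, $N\ge1$, has bounded gaps, so every $x\in Z$ lies in infinitely many $Z_N$. By the Borel--Cantelli lemma, $\mu(Z_N)\ge N^{-2}$ for infinitely many $N$. For these $N$, the set $Z_N$ contains a $2^{-N}$-separated set $D_N$ with at least $2^{(s-o(1))N}$ points.

Proposition \ref{p-magnify} gives a measure $\PP$ with
$$
\mu_\PP=\mu,\qquad\int\chi\,d\nu_\PP\ge\e,\qquad\int\dfib(\PP_\omega)\,d\PP(\omega)\ge s .
$$
Since $\mu$ is ergodic, almost every component $\PP_\omega$ has first marginal $\mu$. By Theorem \ref{t-fiber},
$$
\dfib(\PP_\omega)\le\max\{0,\ s+\HD(\nu_{\PP_\omega})-1\}\le s .
$$
So equality holds almost everywhere. As $s>0$, this forces $\HD(\nu_{\PP_\omega})=1$, that is, $\nu_{\PP_\omega}=m_g$. Hence $\nu_\PP=m_g$, which contradicts $\int\chi\,d\nu_\PP\ge\e$.
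\end{proof}

For example, almost every point of the middle-third Cantor set, for its natural measure, is generic for $m_g$ whenever $g$ is a real-analytic expanding endomorphism which is not linearizable. This is so even if $g$ is an arbitrarily small perturbation of $x\mapsto3x$.

We finish with the Gauss map $x\mapsto\{1/x\}$. Its limit geometries are parametrized by the fiber coordinate of its natural extension, which is the skew product used in \cite{MU}.

\begin{cor}[Continued fractions with bounded digits]\label{c-gauss}
Let $A\subset I$ be a compact set of irrational numbers with uniformly bounded partial quotients, invariant under the Gauss map. Let $g$ be a real-analytic expanding endomorphism which is not linearizable, and let $B$ be a closed $g$-invariant set. Then \eqref{main} holds for every $C^1$ diffeomorphism $h$ from $I$ onto an arc of $\T$.
\end{cor}

\begin{proof}
Let $M$ bound the partial quotients. The maps $x\mapsto1/(i+1/(j+x))$, $1\le i,j\le M$, form a conformal system $\cS$, and $A$ is coded by a subshift of it. Suppose that the digits of a past $\theta$, read backwards, are the partial quotients of $v\in(0,1)$. The recursion for the denominators of the convergents gives
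$$
k_\theta(x)=\frac{(1+v)x}{1+vx}.
$$
Different pasts give different poles $-1/v$. So every holonomy of $\cS$ is a M\"obius map which is not affine, and $\cS$ is nowhere linear. The holonomies of $\cS_g$ are analytic on all of $\R$, so the two systems have no common holonomy. By Theorem \ref{t-GS} they are independent. Reflecting $g$ and cutting $I$ as in the proof of Theorem \ref{t-main}, we conclude by Theorem \ref{t-sets}.
\end{proof}

\begin{thebibliography}{ARW2}

\bibitem[ARW1]{ARW1} A. Algom, F. Rodriguez Hertz, Z. Wang, \emph{Pointwise normality and Fourier decay for self-conformal measures}, Adv. Math. 393 (2021).

\bibitem[ARW2]{ARW2} A. Algom, F. Rodriguez Hertz, Z. Wang,\emph{ Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem[Au]{Au} T. Austin, \emph{A new dynamical proof of the Shmerkin--Wu theorem}, J. Mod. Dyn. 18 (2022), 1--11.

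\bibitem[BHR]{BHR} B. B\'ar\'any, M. Hochman, A. Rapaport, \emph{Hausdorff dimension of planar self-affine sets and measures}, Invent. Math. 216 (2019), 601--659.

\bibitem[Fu]{Fu} H. Furstenberg, \emph{Intersections of Cantor sets and transversality of semigroups}, in: Problems in Analysis, Princeton Univ. Press, 1970, 41--59.

\bibitem[GS]{GS} R. Gao, W. Shen, \emph{Low complexity of optimizing measures over an expanding circle map}, arXiv:2206.05467.

\bibitem[GP]{GP} D. Gatzouras, Y. Peres, \emph{Invariant measures of full dimension for some expanding maps}, Ergodic Theory Dynam. Systems 17 (1997), 147--167.

\bibitem[Ho]{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014), 773--822.

\bibitem[HS1]{HS1} M. Hochman, P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012), 1001--1059.

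\bibitem[HS2]{HS} M. Hochman, P. Shmerkin, \emph{Equidistribution from fractal measures}, Invent. Math. 202 (2015), 427--479.

\bibitem[Hos]{Hos} B. Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. 91 (1995), 419--428.

\bibitem[JR]{JR} T. Jordan, A. Rapaport, \emph{Dimension of ergodic measures projected onto self-similar sets with overlaps}, Proc. Lond. Math. Soc. 122 (2021), 191--206.

\bibitem[MU]{MU} E. Mihailescu, M. Urba\'nski, \emph{Skew product Smale endomorphisms over countable shifts of finite type}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[MY]{MY} C. G. Moreira, J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001), 45--96.

\bibitem[PU]{PU} F. Przytycki, M. Urba\'nski, \emph{Conformal Fractals: Ergodic Theory Methods}, Cambridge Univ. Press, 2010.

\bibitem[RS]{RS} H. Ren, W. Shen, \emph{A dichotomy for the Weierstrass-type functions}, Invent. Math. 226 (2021), 1057--1100.

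\bibitem[Sh]{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019), 319--391.

\bibitem[SS]{SS} M. Shub, D. Sullivan, \emph{Expanding endomorphisms of the circle revisited}, Ergodic Theory Dynam. Systems 5 (1985), 285--289.

\bibitem[SW]{SW} D. Simmons, B. Weiss, \emph{Random walks on homogeneous spaces and Diophantine approximation on fractals}, Invent. Math. 216 (2019), 337--394.

\bibitem[Su]{Su} D. Sullivan, \emph{Differentiable structures on fractal-like sets, determined by intrinsic scaling functions on dual Cantor sets}, Proc. Sympos. Pure Math. 48 (1988), 15--23.

\bibitem[Wu]{Wu} M. Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. 189 (2019), 707--751.

\end{thebibliography}

\end{document}
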